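\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}
\usepackage{times}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
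\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Braided tensor categories with torsion-free monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be an affine supergroup over $\CC$ with Lie superalgebra $\g$, let
$u\in G$ satisfy $u^2=1$ and act by parity on $\mathcal O(G)$, and let
$t\in(S^2\g)^G$. Drinfeld \cite{Dr1,Dr2} showed that the
Knizhnik--Zamolodchikov (KZ) equations deform the symmetric category
$\Rep(G,u)$ into a braided category $\cC(G,u,t)$, and that this construction
accounts for all formal braided deformations. By Deligne's theorem
\cite{De2}, every symmetric tensor category of exponential growth is some
$\Rep(G,u)$. It is therefore natural to ask which braided categories over
$\CC$ are of the form $\cC(G,u,t)$.

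Etingof and Gelaki \cite{EG} proved that this is so for {\it quasisymmetric}
categories, in which the squared braiding $\beta^2$ is trivial on products of
simple objects. There $\beta^2-1$ is nilpotent, so Drinfeld's series are finite
sums. The argument fails once $\beta^2$ has an eigenvalue other than $1$, and so
it misses the most basic example, the representations of $U_q(\g)$ with $q$ not
a root of unity. For categories of this kind there are reconstruction
theorems, due to Kazhdan and Wenzl in type $A$ \cite{KW}, to Tuba and Wenzl in
types $BCD$ \cite{TW}, and to Martirosyan and Wenzl in type $G_2$ \cite{MW}.
These theorems prescribe the fusion rules and treat one Lie type at a time.

The goal of this paper is to extend the theorem of \cite{EG} to nontrivial
eigenvalues, without prescribing the fusion rules. Some condition on the
eigenvalues is needed to exclude quantum groups at roots of unity, and we ask
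that they generate a free abelian group. Our main result, Theorem \ref{main},
says that such a category is $\cC(G,u,t)$ provided it is {\it quasimodular}.
This means that the subcategory generated by its simple objects maps to
$\cS\boxtimes\cD$, where $\cS$ is symmetric, and $\cD$ is a finitely generated
semisimple category with nondegenerate (possibly infinite) $S$-matrix, subject
to the same condition on eigenvalues. The classification of quasisymmetric
categories is the case $\cD={\rm Vec}$. We expect that quasimodularity can be
dropped, but we do not prove this; see Remark \ref{open}.

In Section 2 we replace the Grothendieck--Teichm\"uller semigroup used in
\cite{EG} by the Riemann--Hilbert correspondence. This reduces the problem to
the triviality of certain vector bundles on $\PP^1$. In Section 3, which is the
heart of the paper, we show that the pure braid characters of a modular category
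become trivial when its twist tends to $1$. In Section 4 we produce such a
degeneration from a single category by Galois conjugation, and deduce the main
theorem. In Section 5 we apply it to the fusion rules of an arbitrary simple
group, including $F_4,E_6,E_7,E_8$. We also treat $C^*$-categories with
positive $\beta^2$, where no nondegeneracy is needed.

Several ingredients are borrowed. Section 2 reverses Drinfeld's derivation of
the pentagon and hexagon relations from the KZ equations. Lemma \ref{twist} uses
the determinant argument of Vafa \cite{V}. The algebraic description of ribbon
categories in Section 4 is that of Bakalov and Kirillov \cite{BK}; its
arithmetic was studied for fusion categories by Godfard \cite{Go}. The
transcendence argument of Subsection \ref{arb} is modeled on Simpson \cite{Si},
and the positivity argument of Theorem \ref{unitary} goes back to Gohberg and
Krein \cite{GK}.

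\section{Drinfeld categories}

By a tensor category we mean a rigid $\CC$-linear abelian monoidal category
with $\End(\one)=\CC$, finite dimensional morphism spaces, and objects of finite
length. We always assume exponential growth: the length of $X^{\ot n}$ is at
most $N_X^n$ for some constant $N_X$. Tensor functors are exact and faithful.
As in \cite{EG}, $\cC_s\subset\cC$ consists of the subquotients of sums of tensor
products of simple objects.

We will use the following theorem of Etingof and Penneys, valid over any
algebraically closed field.

\begin{theorem}[\cite{EP}, Corollary 1.3]\label{EP}
A semisimple braided monoidal category whose Grothendieck ring is a based ring
of exponential growth is rigid.
\end{theorem}

\subsection{Monodromy and logarithms}

\begin{definition}
The {\it monodromy group} of a braided tensor category is the subgroup of
$\CC^\times$ generated by the eigenvalues of all the operators
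$\beta^2=\beta_{Y,X}\beta_{X,Y}$. A {\it logarithm} of a subgroup
$\Gamma\subset\CC^\times$ is a homomorphism $\ell:\Gamma\to\CC$ such that
$e^{2\pi i\ell(\gamma)}=\gamma$.
\end{definition}

Every free abelian $\Gamma$ has a logarithm. In this section we fix any pair
$(\Gamma,\ell)$, and consider braided categories whose monodromy group lies in
$\Gamma$. Set $\Lambda=\ell(\Gamma)$. Then $\ell$ is injective and
$\Lambda\cap\ZZ=0$, so $\QQ\Lambda\cap\QQ=0$.

An {\it infinitesimal braiding} on a symmetric category with symmetry $c$ is a
natural endomorphism $t$ of $X\ot Y$ which commutes with $c$ and satisfies
$t_{12,3}=t_{13}+t_{23}$. On $\Rep(G,u)$ this is an element of $(S^2\g)^G$.

If $A,B$ are matrices with eigenvalues in $\Lambda$, then the equation
\begin{equation}\label{fuchs}
\frac{dF}{dz}=\Bigl(\frac Az+\frac B{z-1}\Bigr)F
\end{equation}
is nonresonant at $0$ and $1$. So it has unique solutions $F_0\sim z^A$ and
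$F_1\sim(1-z)^B$, and we put $\Phi(A,B)=F_1^{-1}F_0$. Given a symmetric category
with associativity constraint $\alpha^0$, and an infinitesimal braiding with
eigenvalues in $\Lambda$, Drinfeld's formulas
\begin{equation}\label{KZ}
\alpha=\alpha^0\circ\Phi(t_{12},t_{23}),\qquad \beta=c\circ e^{\pi it}
\end{equation}
define a braided monoidal structure \cite{Dr1,Dr2}. For $\Rep(G,u)$ we denote
the result by $\cC(G,u,t)$. (The tensor $t$ of \cite{EG} is $2\pi i$ times
ours.)

\subsection{Deligne extensions}

Let $V$ be a local system on $\PP^1\setminus\{0,1,\infty\}$ whose three local
monodromies have eigenvalues in $\Gamma$. It has a unique extension
$\widetilde V$ to a bundle on $\PP^1$ with a logarithmic connection whose
residues have eigenvalues in $\Lambda$ \cite{De1}. The functor
$V\mapsto\widetilde V$ is exact and respects tensor products. The determinants
of the local monodromies have product $1$, so $\deg\widetilde V=0$.

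\begin{definition}
We say that $V$ is {\it $\ell$-trivial} if $\widetilde V$ is a trivial bundle.
Equivalently, $V$ is the sheaf of solutions of an equation \eqref{fuchs} in
which $A$, $B$ and $A+B$ have eigenvalues in $\Lambda$.
\end{definition}

\begin{lemma}\label{serre}
$V$ is $\ell$-trivial if and only if its composition factors are. This property
is preserved by tensoring with rank one local systems with monodromy in
$\Gamma$.
\end{lemma}

\begin{proof}
On $\PP^1$, degree zero subbundles and quotient bundles of a trivial bundle are
trivial. So are extensions of trivial bundles and line bundles of degree zero.
\end{proof}

For objects $T,X,Y,Z$ of a braided tensor category $\cC$, let $V(T;X,Y,Z)$ be
the local system with fiber $\Hom(T,(X\ot Y)\ot Z)$ and monodromies
$\beta_{12}^2$ at $0$ and $\beta^2_{23}$ at $1$. Their product is conjugate to
the squared braiding of $Y$ with $X\ot Z$, so its eigenvalues lie in $\Gamma$.
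We call $\cC$ {\it $\ell$-trivial} if all these local systems are.

By Lemma \ref{serre} and left exactness of $\Hom(T,-)$, it suffices to check
this for simple $X,Y,Z$. Then $T$ can be replaced by a quotient lying in
$\cC_s$. Hence $\cC$ is $\ell$-trivial as soon as $\cC_s$ admits a braided
tensor functor to an $\ell$-trivial category.

\subsection{Inverting Drinfeld's construction}

Let $t\in\End(X\ot Y)$ be the unique operator with eigenvalues in $\Lambda$ and
$e^{2\pi it}=\beta^2$. Put $c=\beta e^{-\pi it}$. Both are natural, $c^2=1$, and
$c$ commutes with $t$.

\begin{proposition}\label{inv}
Let $\cC$ be $\ell$-trivial. There is an associativity constraint $\alpha^0$
such that $(\cC,\ot,\alpha^0,c)$ is a symmetric monoidal category, $t$ is an
infinitesimal braiding on it, and \eqref{KZ} holds. This construction commutes
with braided tensor functors and is inverse to \eqref{KZ}.
\end{proposition}

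\begin{proof}
Objects $T,X_1,\dots,X_n$ define a local system $\cV_n$ on the space of
configurations $(z_1,\dots,z_n)$ in $\CC$ modulo translations. A bracketed
ordering $p$ of the $X_i$ determines an asymptotic zone of real configurations,
in which the fiber of $\cV_n$ is $\Hom(T,p(X_1,\dots,X_n))$. The constraint
$\alpha$ is transport along the real line, and $\beta$ is transport along a
half-turn. The slice $z_n-z_1=1$ is the moduli space $M_{0,n+1}$. The monodromy
around each of its boundary divisors is a product of commuting conjugates of
operators $\beta^{\pm2}$, so has eigenvalues in $\Gamma$.

{\it Step 1. The hexagons.} The restriction of $\cV_3$ to the slice is
$V=V(T;X_1,X_2,X_3)$, so it is given by an equation \eqref{fuchs} on
$H=H^0(\widetilde V)$. Let $N\in\End H$ be induced by applying $\ell$ to the
full twist, which is central. Then $\cV_3$ is the sheaf of solutions of
$$
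dF=\sum_{i<j}A_{ij}\,d\log(z_i-z_j)\,F,\qquad
A_{12}=A,\quad A_{23}=B,\quad A_{13}=N-A-B.
$$
The $A_{ij}$ and their sum have eigenvalues in $\Lambda$. By uniqueness of
Deligne extensions, such a presentation is unique up to a unique isomorphism.
Thus it is natural in the objects and independent of their numbering.

Each of the twelve bracketed orderings $p$ gives an isomorphism
$\iota_p:H\to\Hom(T,p(X_1,X_2,X_3))$. For instance, $\iota_{(ij)k}(y)$ is the
solution with asymptotics
$$
(z_j-z_i)^{A_{ij}}(z_k-z_i)^{A_{ik}+A_{jk}}y,\qquad 0<z_j-z_i\ll z_k-z_i.
$$
Comparing monodromies, we see that $\iota_{(ij)k}$ carries $A_{ij}$ to
$t_{X_i,X_j}\ot1$ and $A_{ik}+A_{jk}$ to $t_{X_i\ot X_j,X_k}$. A half-turn
multiplies the relevant difference of coordinates by $e^{\pi i}$. Hence
$\iota_{p'}\iota_p^{-1}$ is induced by $c$ whenever $p'$ is obtained by
exchanging the two factors of a bracket in $p$.

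Define $\alpha^0$, by Yoneda's lemma, as $\iota_{1(23)}\iota_{(12)3}^{-1}$. Both
sides of a hexagon for $(\alpha^0,c)$ are then the same map
$\iota_{p'}\iota_p^{-1}$. The identity $t_{12,3}=t_{13}+t_{23}$ and formula
\eqref{KZ} are now immediate. If some $X_i=\one$ then $\alpha^0=\alpha$, which
gives the unit axiom.

{\it Step 2. A trivial bundle on $\overline M_{0,5}$.} Let $E$ be the extension
of $\cV_4$ from the slice to $\overline M_{0,5}$ whose residues have eigenvalues
in $\Lambda$. We claim that $E$ is trivial.

Let $D$ be a boundary curve, and $x$ a cross-ratio vanishing to first order on
$D$. Subtracting $\Res_D\,dx/x$ from the connection gives a logarithmic
connection on $E|_D$, again with residue eigenvalues in $\Lambda$. So $E|_D$ is
the Deligne extension of the local system obtained by pushing $D$ off the
boundary in the direction of $x$. Up to commuting automorphisms with eigenvalues
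in $\Gamma$, the monodromies of this local system are those of some
$V(T';X,Y,Z)$. Here either two of the $X_i$ are fused, or one of them is absorbed
into $T'$ by duality. By Lemma \ref{serre}, $E|_D$ is trivial. The boundary curves
span $H^2$, so $c_1(E)=0$.

By \cite[Appendix B]{EV},
$$
{\rm ch}_2(E)=\tfrac12\sum_{D,D'}\tr(\Res_D\Res_{D'})\,D\cdot D'.
$$
Let $\Gamma_0\subset\Gamma$ be generated by the finitely many eigenvalues
involved. The right side is $Q(\ell,\ell)$ for a tensor
$Q\in S^2(\Gamma_0\ot\QQ)$ which depends only on the local system. It is
rational, and stays so when $\ell$ is replaced by $\ell+m$ with
$m\in\Hom(\Gamma_0,\ZZ)$. Hence $Q(\ell,m)\in\QQ\cap\QQ\Lambda=0$ for all $m$.
Since $\ell$ is injective, $Q=0$. Thus ${\rm ch}(E)={\rm rk}\,E$.

Consider a forgetful map $\pi:\overline M_{0,5}\to\PP^1$ and a boundary curve
$D$ which is a section. Each singular fiber consists of two boundary curves. So
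$E$ is trivial on the singular fibers, and hence on a general fiber. Therefore
$\pi_*E(-D)=0$, and $R^1\pi_*E(-D)$ is a torsion sheaf. By Riemann--Roch, its
length is $-{\rm rk}(E)\chi(\mathcal O(-D))=0$. It follows that $E$ is trivial on
every fiber, and $E=\pi^*(E|_D)$ is trivial.

{\it Step 3. The pentagon.} The closure of the region $0=z_1<z_2<z_3<z_4=1$ is a
pentagon whose sides lie on boundary curves. As in Step 1, the fibers of $E$ at
its vertices are identified with the spaces $\Hom(T,p(X_1,\dots,X_4))$. For a
side on $D$, take $x$ to be the diameter of the colliding group of points. The
description of $E|_D$ then shows that its trivialization induces the
corresponding instance of $\alpha^0$ between the fibers at the two endpoints.
Since $E$ is globally trivial, the composite around the pentagon is the identity.

The last assertions follow from the uniqueness in Step 1.
\end{proof}

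\begin{corollary}\label{crit}
Suppose that $\cC_s$ admits a braided tensor functor to $\cS\boxtimes\cD$, where
$\cS$ is a symmetric tensor category and $\cD$ is semisimple and $\ell$-trivial.
Then $\cC\cong\cC(G,u,t)$, where $t$ has eigenvalues in $\Lambda$. Such a triple
$(G,u,t)$ is unique up to isomorphism.
\end{corollary}

\begin{proof}
The category $\cS\boxtimes\cD$ is $\ell$-trivial, hence so is $\cC$. Let us check
that $(\cC,\alpha^0)$ is rigid. Form the two zigzag morphisms from the old
evaluations and coevaluations and the new constraint $\alpha^0$. It suffices to
show that they are invertible, since one can then correct the coevaluation. They
are natural, so we may check this on simple objects, and hence in
$\cS\boxtimes\cD$. In $\cS$ we have $\alpha^0=\alpha$. The category
$(\cD,\alpha^0)$ is rigid by Theorem \ref{EP}, and evaluations and coevaluations
of its simple objects are unique up to scalars. So the zigzags are invertible.

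Deligne's theorem \cite{De2} now identifies $(\cC,\alpha^0,c)$ with $\Rep(G,u)$
for a unique $(G,u)$, and both assertions follow from Proposition \ref{inv}.
\end{proof}

\section{The classical limit of a modular category}

In this section $\cD$ is a semisimple braided tensor category, $K$ is its
Grothendieck ring, and $R=K\ot\CC$. We use the same letter for an object, its
class, and the operator of multiplication by this class.

\subsection{The twist}

\begin{lemma}\label{twist}
Suppose that the monodromy group of $\cD$ lies in $\Gamma$, and let $\ell$ be a
logarithm of $\Gamma$.

(i) There are numbers $w_X\in\frac12\Lambda$, for $X$ simple, such that
$\theta_X=e^{2\pi iw_X}$ is a ribbon structure.

(ii) The operator $w:X\mapsto w_XX$ on $R$ is a differential operator of order
$\le2$, and $w(1)=0$.

(iii) If $\cD$ is finitely $\ot$-generated, then the $w_X$ span a finite
dimensional space over $\QQ$.
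\end{lemma}

\begin{proof}
(i) The ratio of the Drinfeld morphisms of the braiding and of its reverse is an
automorphism $\vartheta$ of the identity functor with
$\vartheta_{X\ot Y}=(\vartheta_X\ot\vartheta_Y)\beta^4$
\cite[Section 8.9]{EGNO}. So for simple $X,Y,Z$, the operator $\beta^4$ is a
scalar on the $Z$-isotypic part of $X\ot Y$. Since $-1\notin\Gamma$, $\beta^2$ is
also a scalar there, say $\gamma$. It does not change when $X,Y,Z$ are dualized.
Let $\gamma_X$ be this scalar for $\one\subset X\ot X^*$. Then
$\gamma_X^{-2}=\vartheta_X\vartheta_{X^*}$, so
$\gamma^4=\gamma_X^2\gamma_Y^2\gamma_Z^{-2}$. Setting
$w_X=-\ell(\gamma_X)/2$, we get $\ell(\gamma)=w_Z-w_X-w_Y$, $w_{X^*}=w_X$ and
$w_\one=0$.

(ii) The squared braiding of $X\ot Y$ with $Z$ is a product of conjugates of
those of $X$ with $Z$ and of $Y$ with $Z$. Take determinants on
$\Hom(T,X\ot Y\ot Z)$ for all simple $T$, and apply $\ell$. We get
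\begin{multline}\label{vafa}
w(XYZ)=w(XY)Z+w(XZ)Y+w(YZ)X\\ -w(X)YZ-w(Y)XZ-w(Z)XY.
\end{multline}
This says that $w$ has order $\le2$.

(iii) Let every simple object occur in a tensor power of $Y$. For $n\ge3$,
apply \eqref{vafa} to $Y^{n-2},Y,Y$. It expresses $w_T$, for
$T\subset Y^{\ot n}$, as a rational combination of the values of $w$ on summands
of lower powers of $Y$.
\end{proof}

\subsection{Modular categories}

Let $\cD$ be ribbon, with dimension function $d$ and twist $\theta$. The
invariant of the Hopf link is the symmetric bilinear form
\begin{equation}\label{hopf}
\langle X,U\rangle=d\bigl(\theta(\theta^{-1}X\cdot\theta^{-1}U)\bigr)
\end{equation}
on $R$. For simple $U$, the map $\chi_U=\langle-,U\rangle/d(U)$ is a character of
$R$.

\begin{definition}
We call $\cD$ {\it modular} if the form \eqref{hopf} has zero kernel. The number
of simple objects may be infinite.
\end{definition}

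By linear independence of characters, this is the same as saying that the
$\chi_U$ are pairwise distinct. In this case they embed $R$ into a product of
fields, so $R$ is reduced. In the setting of Lemma \ref{twist} we always use the
ribbon structure constructed there.

\begin{lemma}\label{bounded}
For a fixed object $B$, the length of $B\ot U$ is bounded independently of the
simple object $U$.
\end{lemma}

\begin{proof}
Let $Y=B^*\ot B$ and $m=\dim\End(B\ot U)=[Y\ot U:U]$. Then
$$
m^n\le\dim\Hom(U\ot U^*,Y^{\ot n})\le{\rm length}(U\ot U^*)\,N_Y^n
$$
for all $n$. Hence $m\le N_Y$.
\end{proof}

\subsection{Monotone braids}

A {\it braid trace} is a number $\tr(b\,|\Hom(T,X_1\ot\dots\ot X_n))$, where
$T$ and the $X_i$ are simple, and $b$ is a framed braid preserving the colors
$X_i$.

Let $\mathsf X\cup\mathsf U\subset S^3$ be the Hopf link. Its complement has two
angular coordinates, one around each component. Let $L$ be a framed oriented
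link in the complement, colored by simple objects. Suppose that along $L$ the
angle around $\mathsf X$ increases, while the angle around $\mathsf U$ either
increases everywhere or decreases everywhere.

Then $L\cup\mathsf U$ is the closure, with axis $\mathsf X$, of a braid $f$ whose
last strand $\mathsf U$ is straight. We call such braids $f$ {\it monotone}, and
denote by $B$ the product of the colors of the other strands. Likewise,
$L\cup\mathsf X$ is the closure, with axis $\mathsf U$, of a braid $f'$, whose
other colors have product $B'$. (In the decreasing case we first reverse $L$ and
dualize its colors.) Define an operator $a_f$ on $R$ by
$$
a_fX=\sum_T\tr(f'\,|\Hom(T,B'\ot X))\,T\qquad(X,T\text{ simple}).
$$
Its matrix entries are braid traces. Color $\mathsf X$ by $X$ and $\mathsf U$ by
$U$, and compute the invariant of $L\cup\mathsf X\cup\mathsf U$ from each of the
two presentations. We get
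\begin{equation}\label{exch}
\chi_U(a_fX)=\sum_{U'\text{ simple}}\frac{d(U')}{d(U)}\,
\tr(f\,|\Hom(U',B\ot U))\,\chi_{U'}(X).
\end{equation}

Positive powers of a monotone braid are monotone. Let
$\rho=\theta_{B\ot U}\theta_U^{-1}$ be the rigid rotation of the strands of $B$
around the last strand. Then $\rho^n$ is monotone for all $n\ne0$. By
\eqref{hopf}, the operator $\theta B\theta^{-1}$ is self-adjoint. So for modular
$\cD$, formula \eqref{exch} gives
\begin{equation}\label{arho}
a_\rho=\theta B\theta^{-1}.
\end{equation}

\subsection{A lemma on differential operators}

Let $R$ be reduced, $\p\subset R$ a minimal prime, $k=R_\p$ its residue field,
and $x:R\to k$ the natural map. Let $\cP$ be the field of Puiseux series in
$\hbar$ over $\overline k$.

\begin{lemma}\label{heat}
Let $w$ be a differential operator of order $\le2$ on $R$ with $w(1)=0$, and let
$B\in R$. Suppose that
$$
\varphi:=x\circ e^{\hbar w}Be^{-\hbar w}=\sum_{i=1}^{e}P_i\tau_i,
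$$
where $P_i\in\cP^\times$, and $\tau_i:R\to\cP$ are distinct $\CC$-algebra
homomorphisms. Then $\ord(\tau_i(X)-x(X))\ge1$ for all $X\in R$, and
$\ord P_i=0$.
\end{lemma}

\begin{proof}
The coefficient of $\hbar^j$ in $e^{\hbar w}Be^{-\hbar w}$ is
$({\rm ad}\,w)^j(B)/j!$, a differential operator of order $\le j$. Taking the
$n$-fold commutator with $X$, we see that
$$
\sum_iP_i\,(\tau_i(X)-x(X))^n\,\tau_i
$$
takes values in $\hbar^nk[[\hbar]]$. The $\tau_i$ are linearly independent, so
the order of $P_i(\tau_i(X)-x(X))^n$ is at least $n-{\rm const}$. Letting
$n\to\infty$ gives the first claim.

The operator $w$ extends uniquely to a differential operator of order $\le2$ on
$k$, and on $\overline k$. Let it act on $\cP$ coefficientwise. For a
$\CC$-linear map $\psi:R\to\cP$ set
$$
\Psi(\psi)=\partial_\hbar\psi-w\circ\psi+\psi\circ w.
$$
Then $\Psi(\varphi)=0$. The ring $R$ acts on such maps by
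$(X\psi)(Y)=\psi(XY)$. Since $\partial_\hbar$ and $w$ have order $\le2$, the map
$\Psi(P_i\tau_i)$ is killed by $(X-\tau_i(X))^3$ for every $X$. Generalized
eigenspaces for distinct characters are independent, so $\Psi(P_i\tau_i)=0$ for
each $i$. Evaluating at $1$, we get $\partial_\hbar P_i=w(P_i)$. If
$\ord P_i\ne0$, the left side has order $\ord P_i-1$, while the right side has
order at least $\ord P_i$. So $\ord P_i=0$.
\end{proof}

\subsection{The limit}

The following theorem is the key step of the paper.

\begin{theorem}\label{limit}
Let $w$ be a differential operator of order $\le2$ on $R$, diagonal in the basis
of simple objects, with $w(1)=0$. Let $\cD_n$ be semisimple ribbon tensor
categories with Grothendieck ring $K$ and twist $e^{h_nw}$, where $h_n\ne0$ and
$h_n\to0$. Assume that:

(a) for any distinct simple $U,U'$ there is $X$ such that
$\chi_U(X)\ne\chi_{U'}(X)$ in $\cD_n$ for all large $n$;

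(b) each braid trace, evaluated in $\cD_n$, is $O(1/|h_n|)$.

Then for every pure braid $\gamma$ on three strands and all simple $T,X,Y,Z$,
$$
\lim_{n\to\infty}\tr(\gamma\,|\Hom_{\cD_n}(T,Y\ot Z\ot X))=[Y\ot Z\ot X:T].
$$
\end{theorem}

\begin{proof}
It suffices to take the limit along an arbitrary nonprincipal ultrafilter. Let
$F$ be the corresponding ultrapower of $\CC$, and $h=(h_n)\in F$. The bounded
sequences form a valuation ring with residue field $\CC$. Let $v$ be its
valuation. We embed $\QQ$ in the divisible value group by setting $v(h)=1$. The
structure constants of the $\cD_n$ define a ribbon category over $F$ with
Grothendieck ring $K$. By (a) it is modular, and by (b) its braid traces have
valuation $\ge-1$. Put $R_F=K\ot F$.

{\it Step 1. Reduction.} We will prove that for every monotone $f$ and every
simple $X$,
\begin{equation}\label{claim}
\text{all coefficients of }\ y=a_fX-X\cdot a_f1\ \text{ have positive valuation.}
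\end{equation}
This implies the theorem. Indeed, straighten the last strand of $\gamma$, and let
$f'$ be the product of $\gamma$ with a large power of the rotation around this
strand. Then $f'$ corresponds to a monotone braid $f$. The rotation acts by the
scalars $\theta_T/\theta_X$, which are congruent to $1$. If the last strand is
colored by $\one$, then $f'$ acts by products of twists, so $a_f1\equiv YZ$. Thus
\eqref{claim} gives $a_fX\equiv YZX$, as required.

Suppose that \eqref{claim} fails. Divide $y$ by a coefficient of least valuation,
and let $\bar y\in R$ be the reduction of the result. Then $\bar y\ne0$.

{\it Step 2. A generic character.} Among the simple $U$ with
$\chi_U(\bar y)\ne0$, choose one for which the number $e$ of nonisomorphic simple
summands $U'$ of $B\ot U$ is maximal. This is possible by modularity and Lemma
\ref{bounded}. Choose $b\in K$ on which these $e$ characters $\chi_{U'}$ take
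distinct values, and put
$$
\mu=\det\bigl(a_\rho(b^{i+j})\bigr)_{0\le i,j<e}\in R_F.
$$
By \eqref{exch}, $\chi_U(\mu)$ is a nonzero multiple of the square of a
Vandermonde determinant. So $\bar y\mu\ne0$, and some minimal prime of the reduced
ring $R_F$ does not contain $\bar y\mu$. It has the form $\p\ot F$, where $\p$ is a
minimal prime of $R$.

A minimal prime of the subring $R_F\subset\prod_UF$ is the contraction of a prime
of the product. So there is an ultrafilter on the set of simple objects such that
the ultraproduct $\chi:R_F\to\Omega$ of the $\chi_U$ has kernel $\p\ot F$. Here
$\Omega$ is the corresponding ultrapower of $F$. For almost all $U$ we have
$\chi_U(\bar y\mu)\ne0$. For such $U$, the number of distinct summands of
$B\ot U$ is at least $e$ by \eqref{exch}, and at most $e$ by maximality. Their
multiplicities are bounded. Hence for every monotone braid $g$ with the same
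colors as $f$, formula \eqref{exch} gives
\begin{equation}\label{gen}
\chi\circ a_g=\sum_{i=1}^ep_i\,\tr(g\,|H_i)\,\tau_i.
\end{equation}
Here $p_i\in\Omega^\times$, the $H_i$ are nonzero finite dimensional braid group
representations over $\Omega$, and the $\tau_i:R_F\to\Omega$ are characters. None
of these depends on $g$. Since $\chi(\mu)\ne0$, the $\tau_i(b)$ are distinct. The
braid $\rho$ acts on $H_i$ by a scalar $\rho_i$, and we put
$P_i=p_i\rho_i\dim H_i$.

Extend $v$ to $(R/\p)\ot F$ by taking the least valuation of the coordinates in a
$\CC$-basis of $R/\p$. This is a valuation, as $R/\p$ is a domain. Extend it
further to $\Omega$. Since $\bar y\notin\p$, our assumption gives
\begin{equation}\label{contra}
v(\chi(y))\le0.
\end{equation}

{\it Step 3. The characters $\tau_i$.} By \eqref{arho}, $a_\rho$ is the value of
$e^{\hbar w}Be^{-\hbar w}$ at $\hbar=h$. The entries of this operator are entire
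functions of $\hbar$, and the value at $h$ of an entire function has valuation
equal to its order of vanishing at $0$. So the subfield $\Omega_0\subset\Omega$
generated by $R/\p$ and such values is a valued subfield of $k((\hbar))$, and it
contains $\chi(a_\rho R)$.

By \eqref{gen}, the $\tau_i(b)$ are the roots of the minimal linear recurrence
of the sequence $\chi(a_\rho b^j)$. The $P_i$ and the $P_i\tau_i(X')$, $X'\in R$,
are then found from Vandermonde systems. So all these elements lie in a finite
extension of $\Omega_0$. This extension embeds into the algebraically closed
field $\cP$ as a valued field. Lemma \ref{heat} now yields
\begin{equation}\label{est}
v(P_i)=0,\qquad v(\tau_i(X')-\chi(X'))\ge1\quad(X'\in R).
\end{equation}
Moreover, $v(\tau_i(b)-\tau_j(b))\in\QQ$ for $i\ne j$.

{\it Step 4. The coefficients.} By (b), $v(\chi(a_gb^j))\ge-1$. Solving the
Vandermonde system \eqref{gen}, we find an integer $N$ such that
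$$
v\bigl(p_i\tr(g\,|H_i)\bigr)\ge-N\quad\text{for all monotone }g.
$$
For $g=\rho^n$ this says that $(n-1)v(\rho_i)\ge-N$ for all $n\ne0$. Hence
$v(p_i)=-v(\rho_i)$ is smaller in absolute value than every positive rational
number. For $g=f^n$ we then get $v(\tr(f^n|H_i))\ge-N-1$ for all $n\ge1$. By
Newton's identities, the eigenvalues of $h^{N+1}f^n$ on $H_i$ have nonnegative
valuation. So those of $f$ have valuation $\ge-(N+1)/n$ for every $n$. In
particular, $v(p_i\tr(f|H_i))\ge-1/2$.

Finally, \eqref{gen} gives
$$
\chi(y)=\sum_ip_i\tr(f\,|H_i)\,\bigl(\tau_i(X)-\chi(X)\bigr).
$$
By \eqref{est}, $v(\chi(y))\ge1/2$. This contradicts \eqref{contra}.
\end{proof}

\section{Classification of quasimodular categories}

\subsection{The main theorem}

Let $\Gamma\subset\CC^\times$ be a free abelian group.

\begin{definition}
A braided tensor category $\cC$ is {\it quasimodular} (with monodromy in
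$\Gamma$) if $\cC_s$ admits a braided tensor functor to $\cS\boxtimes\cD$, where
$\cS$ is a symmetric tensor category, and $\cD$ is a finitely $\ot$-generated
modular category with monodromy group contained in $\Gamma$.
\end{definition}

\begin{example}
Quasisymmetric categories are quasimodular, with $\cS=\cC_s$, $\cD={\rm Vec}$ and
$\Gamma=1$. For $\g$ simple and $q$ not a root of unity, the category of type one
representations of $U_q(\g)$ is modular; see Proposition \ref{definite}.
\end{example}

Our main result is as follows.

\begin{theorem}\label{main}
Let $\cC$ be a quasimodular category with monodromy in a free abelian group
$\Gamma$, and let $\ell$ be any logarithm of $\Gamma$.

(i) $\cC$ is equivalent, as a braided tensor category, to $\cC(G,u,t)$, where
$t\in(S^2\g)^G$ acts on all tensor products with eigenvalues in $\ell(\Gamma)$.

(ii) The triple $(G,u,t)$ is determined by $\cC$ and $\ell$ up to isomorphism.

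(iii) In particular, every finitely $\ot$-generated modular category with free
abelian monodromy group is $\cC(G,u,t)$ with $\Rep(G,u)$ semisimple.
\end{theorem}

By Corollary \ref{crit}, we have to prove that $\cD$ is $\ell$-trivial. This
occupies the rest of the section.

By Lemma \ref{twist}, the $w_X$ generate a subgroup of finite rank in the free
abelian group $\frac12\Lambda$. Choose a basis $s_1,\dots,s_r$ of this subgroup,
and write $w=\sum s_jw_j$. The operators $w_j$ have integer eigenvalues, and each
of them satisfies \eqref{vafa}.

We fix $K$ and the $w_j$, and let $s$ vary. Call $s\in\CC^r$ a {\it parameter} if
$1,s_1,\dots,s_r$ are linearly independent over $\QQ$. Let $\cM(s)$ be the class
of modular categories with Grothendieck ring $K$ and twist
$\exp(2\pi i\sum s_jw_j)$. A parameter defines a logarithm $q_j\mapsto s_j$ of
the group generated by the $q_j=e^{2\pi is_j}$, so we may speak of
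$s$-triviality. Note that $\cM(s-m)=\cM(s)$ for $m\in\ZZ^r$, although the
logarithm changes. We must show that every $\cD\in\cM(s)$ is $s$-trivial. Below,
$V$ stands for one of the local systems $V(T;X,Y,Z)$ with simple labels.

\subsection{Two Galois actions}\label{galois}

Let $\sigma\in{\rm Aut}(\CC/\Qb)$ and $\cD\in\cM(s)$. Applying $\sigma$ to the
structure constants gives the {\it Betti conjugate} of $\cD$. It lies in
$\cM(s')$ for any $s'$ with $e^{2\pi is'_j}=\sigma(q_j)$.

There is a second action. By \cite[Sections 5.3, 5.4, 6.4]{BK}, a weakly ribbon
structure on a semisimple category is equivalent to a complex algebraic modular
functor of genus zero. The latter consists of the regular singular connections
attached to the local systems $\cV_n$, on the moduli spaces of pointed rational
curves with tangent vectors, together with compatible permutation, unit and
gluing isomorphisms. The constraints are recovered by transport between
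asymptotic zones. In genus zero each axiom involves only finitely many simple
objects, so their total number need not be finite.

These data are algebraic, so we can apply $\sigma$ to them. The resulting
category $\cD^\sigma$, the {\it de Rham conjugate} of $\cD$, has Grothendieck ring
$K$. It is therefore rigid by Theorem \ref{EP}. Residues are conjugated by
$\sigma$, so its twist has parameter $\sigma(s)$. A Deligne extension is
characterized by the eigenvalues of its residues, so for $m\in\ZZ^r$,
\begin{equation}\label{conj}
V(\cD)\text{ is $(s-m)$-trivial}\iff V(\cD^\sigma)\text{ is
$(\sigma(s)-m)$-trivial.}
\end{equation}

Any finite part of the algebraic data spreads out over a smooth irreducible
variety $M$ over $\Qb$, with a morphism $s:M\to\mathbb A^r$. The category $\cD$
corresponds to a point $z\in M(\CC)$ which is {\it generic}, i.e., lies in no
proper $\Qb$-subvariety. The category $\cD^\sigma$ corresponds to $\sigma(z)$,
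and all generic points arise in this way. Given finitely many braid traces and
numbers $\chi_U(X)$, we can choose $M$ so that they extend to functions on the
connected manifold $M(\CC)$. Braid traces are traces of monodromy, so they are
holomorphic. The $\chi_U(X)$ are meromorphic, since transport to an asymptotic
zone can have poles at resonances.

All the data are defined over a countable field, whose embeddings into $\CC$ form
a Baire space. So, given countably many varieties $M$ and a proper closed analytic
subset of each, there is $\sigma$ for which the points $\sigma(z)$ avoid all these
subsets. We call such $\sigma$ very general. Since $\cD$ is modular, so is
$\cD^\sigma$ for very general $\sigma$.

\subsection{Algebraically independent parameters}

In this subsection $s_1,\dots,s_r$ are algebraically independent, and
$\cD\in\cM(s)$.

\begin{lemma}\label{almost}
There is a sequence $m_n\in\ZZ^r$ such that each $V(\cD)$ is $(s-m_n)$-trivial
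for all large $n$.
\end{lemma}

\begin{proof}
For every pair of distinct simple objects $U,U'$, choose $X$ with
$\chi_U(X)-\chi_{U'}(X)\ne0$. Enumerate these differences, and also the braid
traces. Let $M_n$ be a variety as above for the first $n$ members of both lists.
The map $s:M_n\to\mathbb A^r$ is dominant, and we may assume that it is smooth.
Its image is Zariski open, so there is $z_n\in M_n(\CC)$ with
$m_n:=s(z_n)\in\ZZ^r$. Near $z_n$, the map $s$ is a projection, and the first $n$
braid traces are bounded by some $C_n\ge1$.

Call a point of $M_n(\CC)$ admissible if it is generic and the first $n$
differences do not vanish at it. The other points form a meager set. By the
Kuratowski--Ulam theorem, there is $\xi\in\CC^r$ such that for every $n$ there
are admissible points arbitrarily close to $z_n$ lying over
$m_n+\CC^\times\xi$. Choose one over $m_n+h_n\xi$, with $0<|h_n|<1/(nC_n)$, and
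let $\cD_n=\cD^{\sigma_n}$ be a corresponding de Rham conjugate. Since the $w_j$
have integer eigenvalues, its twist is $\exp(2\pi ih_n\sum\xi_jw_j)$. So Theorem
\ref{limit} applies, and the character of $V(\cD_n)$ tends to that of the trivial
local system.

It follows that in suitable bases the monodromy matrices $g_0,g_1$ of the
semisimplification of $V(\cD_n)$ tend to $1$. Indeed, choose the bases so that
$(g_0-1,g_1-1)$ has minimal norm in its closed orbit. If these norms did not tend
to $0$, rescaling would give in the limit a nonzero minimal vector at which all
invariants of positive degree vanish. This is impossible by \cite{KN}.

The map from pairs $(A,B)$ to the monodromy of \eqref{fuchs} is a local
biholomorphism at $(0,0)$. So for large $n$, the semisimplification of
$V(\cD_n)$ is given by \eqref{fuchs} with $A,B$ tending to $0$. The eigenvalues of
$A$, $B$, $A+B$ are then the small logarithms of the eigenvalues of monodromy.
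These are the values of the logarithm $h_n\xi=\sigma_n(s)-m_n$. The result follows
from Lemma \ref{serre} and \eqref{conj}.
\end{proof}

Let $\cS$ be a semisimple symmetric tensor category over $\Qb$ with Grothendieck
ring $K$. Let $t^{(j)}$ act on the $Z$-isotypic part of $X\ot Y$ by the integer
$(w_j)_Z-(w_j)_X-(w_j)_Y$. If all $t^{(j)}$ are infinitesimal braidings, then for
each parameter $s'$ we let $\cS(s')$ be the category over $\CC$ given by
\eqref{KZ} with $t=\sum s'_jt^{(j)}$. It is rigid by Theorem \ref{EP}.

\begin{proposition}\label{generic}
The category $\cD$ is $s$-trivial, and is of the form $\cS(s)$.
\end{proposition}

\begin{proof}
In Proposition \ref{inv}, the construction of $\alpha^0$ and the proof of the
axioms for given objects of $\cD$ involve only finitely many $V$. By Lemma
\ref{almost}, they can be carried out with the logarithm $s-m_n$ for all large
$n$. Taking the ultraproduct of the structure constants, we obtain a semisimple
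symmetric category over an ultrapower $F$ of $\CC$, with Grothendieck ring $K$.
It is rigid by Theorem \ref{EP}. It has the infinitesimal braiding
$\sum\tilde s_jt^{(j)}$, where $\tilde s\in F^r$ is the sequence $s-m_n$.

By Deligne's theorem, this category is $\Rep(G,u)$ for a linearly reductive
algebraic supergroup $G$. Such a supergroup is the semidirect product of a
product of supergroups $OSp(1|2n_i)$ with an ordinary reductive group which
permutes the factors \cite{W}. So $(G,u)$ is defined over $\Qb$, and our category
comes from a category $\cS$ over $\Qb$. The $\tilde s_j$ are linearly independent
over $\Qb$, so each $t^{(j)}$ is an infinitesimal braiding on $\cS$. By
\eqref{KZ} and \L o\'s's theorem, any given finite part of the structure of $\cD$
is isomorphic to that of $\cS(s-m_n)$ for almost all $n$.

In particular, none of the differences chosen in Lemma \ref{almost} vanishes
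identically on the family $\cS(s')$. Also, for a given $V$, we have
$V(\cD)\cong V(\cS(s-m))$ for some $m\in\ZZ^r$.

Now repeat the proof of Lemma \ref{almost} for $\cS(s-m)$. Its connections are
the KZ connections, which depend linearly on the parameter and have algebraic
coefficients. So we can take $M_n=\mathbb A^r$, and $z_n$ can be any integer
point. Taking $z_n=-m$ for all $n$, we find that $V(\cS(s-m))$ is $s$-trivial.

Thus $\cD$ is $s$-trivial. Proposition \ref{inv} now applies to $\cD$ over $\CC$,
and the descent to $\Qb$ used above gives the second assertion.
\end{proof}

\subsection{Arbitrary parameters}\label{arb}

Fix the labels of $V$. Let $\mathcal X$ be the character variety of
representations of dimension ${\rm rk}\,V$ of the free group on two generators.
Consider all tuples of matrices $A_j,B_j$ over $\Qb$ such that, for all
$s'\in\CC^r$, the matrices $A=\sum s'_jA_j$, $B=\sum s'_jB_j$ and $A+B$ have
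eigenvalues in $\sum\ZZ s'_j$. For each tuple, the monodromy of \eqref{fuchs}
defines a holomorphic map $\CC^r\to\mathcal X$. Let
$\Sigma\subset\CC^r\times\mathcal X$ be the union of the graphs of these maps. It
is a countable union of closed analytic sets.

Call a pair $(\cD,s)$, with $\cD\in\cM(s)$, {\it bad} if
$(s,[V(\cD)])\notin\Sigma$. By Lemma \ref{serre}, it suffices to show that there
are no bad pairs. Suppose that there are, and choose one for which the
transcendence degree $\delta$ of $\QQ(s)$ is maximal. By Proposition
\ref{generic}, $\delta<r$.

Let $\mathcal W\subset\CC^r$ be the $\Qb$-Zariski closure of $s$, and let
$\mathcal Z\subset(\CC^\times)^r$ be the $\Qb$-Zariski closure of
$\exp(2\pi i\mathcal W)$. Both are irreducible, and
$\dim\mathcal Z\ge\dim\mathcal W=\delta$. A variety $M$ as in Subsection
\ref{galois} dominates $\mathcal W$. The preimage of $\Sigma$ in $M(\CC)$ is a
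countable union of analytic subsets, which are proper since they miss the point
corresponding to $\cD$. So, replacing $(\cD,s)$ by a very general de Rham
conjugate, we may assume that $q=\exp(2\pi is)$ is a generic point of $\mathcal Z$.

Next, the point $(q,[V(\cD)])$ is a smooth point of its $\Qb$-Zariski closure,
and this closure dominates $\mathcal Z$. On a small connected neighborhood of the
point, $s$ extends holomorphically as a logarithm of $q$. Very general points of
the neighborhood come from Betti conjugates of $\cD$, and avoid $\Sigma$. They
give bad pairs whose parameter has transcendence degree at least
$\dim\mathcal Z$. By maximality, $\dim\mathcal Z=\delta$.

By Ax's theorem \cite{Ax}, an irreducible subvariety of $\CC^r$ whose exponential
lies in a variety of the same dimension is a translate of a rational subspace.
Since $\delta<r$, some nonzero linear form $\sum n_js_j$ with integer coefficients
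has a constant value $\lambda$ on $\mathcal W$. Then $\prod q_j^{n_j}$ has the
constant value $e^{2\pi i\lambda}$ on $\mathcal Z$. (Indeed,
$\exp(2\pi i\mathcal W)$ is a coset of a subtorus of dimension $\delta$, so it
equals $\mathcal Z$.) Both varieties are defined over $\Qb$, so both $\lambda$ and
$e^{2\pi i\lambda}$ are algebraic. By the Gelfond--Schneider theorem,
$\lambda\in\QQ$. This contradicts the definition of a parameter.

Theorem \ref{main} is proved.\qed

\section{Applications}

\subsection{Fusion rules of simple groups}

Modularity can often be read off from the twist.

\begin{proposition}\label{definite}
In the setting of Lemma \ref{twist}, suppose that there is $\kappa\in\CC$ with
${\rm Re}(\kappa w_X)>0$ for all simple $X\ne\one$. (This holds, for example, if
$|\theta_X|>1$ for all such $X$.) Then $\cD$ is modular.
\end{proposition}

\begin{proof}
For $n\ge1$, the operator $\theta^nB\theta^{-n}$ is of the form $a_f$, with $f'$
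the $n$-th power of the rotation. So by \eqref{exch} it preserves the kernel $I$ of
\eqref{hopf}. By a Vandermonde argument, $I$ is preserved by the component
$B_\lambda$ of $B$ which shifts the eigenvalue of $w$ by a given number $\lambda$.

Let $y\in I$ be nonzero, and let $U$ be a simple object occurring in $y$ with
${\rm Re}(\kappa w_U)$ maximal. Take $B=U^*$ and $\lambda=-w_U$. Every simple $X$
occurring in $B_\lambda y$ has ${\rm Re}(\kappa w_X)\le0$, so $X=\one$. The
coefficient of $\one$ in $B_\lambda y$ is that of $U$ in $y$. Thus $1\in I$,
contradicting $\langle1,1\rangle=1$.
\end{proof}

\begin{corollary}\label{simple}
Let $H$ be a connected algebraic group with simple Lie algebra, of any type. Let
$\cD$ be a semisimple braided tensor category with the fusion rules of $\Rep(H)$
and with free abelian monodromy group. Then $\cD\cong\cC(G,u,t)$, where
$\Rep(G,u)$ is a semisimple symmetric category with the same fusion rules.
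\end{corollary}

\begin{proof}
Here $R=\CC[T]^W$, where $T$ is a maximal torus and $W$ is the Weyl group. Extend
$w$ to a differential operator on $\CC(T)$. Let $\Delta$ be the Weyl denominator
and $\varrho$ the Weyl vector. Then $\Delta w\Delta^{-1}(e^\nu)=p(\nu)e^\nu$, where
$p$ is a polynomial of degree $\le2$ with coefficients in $\CC(T)$. By the Weyl
character formula,
$$
\sum_{\sigma\in W}{\rm sgn}(\sigma)\bigl(p(\sigma\nu)-w_\lambda\bigr)
e^{\sigma\nu}=0,\qquad\nu=\lambda+\varrho,
$$
for each dominant weight $\lambda$. Clear the denominators of $p$. If $\lambda$ is
far from the walls, the terms have disjoint supports, so each of them vanishes.
Hence $p$ has constant coefficients and is $W$-invariant. It follows that
$w_\lambda=a(\lambda,\lambda+2\varrho)$ for a constant $a$.

If $a=0$, then $\cD$ is symmetric. Otherwise $\cD$ is modular by Proposition
\ref{definite}. In both cases Theorem \ref{main} applies.
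\end{proof}

Thus, for free abelian monodromy, the reconstruction problem reduces to the
symmetric case in all Lie types at once. The theorems of \cite{KW,TW,MW}, in the
types they cover, also allow torsion in the monodromy group.

\subsection{Categories with positive monodromy}

For $C^*$-categories, $\ell$-triviality can be proved directly, with no
assumption of modularity or finite generation.

\begin{theorem}\label{unitary}
Let $\cC$ be a braided tensor category such that $\cC_s$ is a $C^*$-tensor
category in which all $\beta^2$ are positive operators. Then
$\cC\cong\cC(G,u,t)$, where $t$ has purely imaginary eigenvalues. This triple is
unique up to isomorphism.
\end{theorem}

\begin{proof}
Take $\Gamma=\mathbb R_{>0}$ and $\ell=(2\pi i)^{-1}\log$. The category $\cC_s$ is
semisimple, so by Corollary \ref{crit} it suffices to show that it is
$\ell$-trivial. Since $\deg\widetilde V=0$, we need to show that a section $f$ of
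$\widetilde V$ vanishing at $\infty$ is zero.

Trivialize $V$ on the plane slit along $(-\infty,0]$ and $[1,\infty)$. Then $f$
becomes a holomorphic function with values in the Hilbert space
$\Hom(T,(X\ot Y)\ot Z)$. Its boundary values on the real line satisfy
$f_+=gf_-$, where $g$ is $\beta_{12}^{\pm2}$, $1$ and $\beta_{23}^{\pm2}$ on the
three intervals. These operators are positive, since $\alpha$ is unitary. As
$\Lambda\subset i\mathbb R$, up to powers of logarithms $f$ is bounded near $0$
and $1$, and is $O(1/|z|)$ at infinity. Cauchy's theorem for the holomorphic
function $(f(z),f(\bar z))$ on the upper half-plane gives
$\int_{\mathbb R}(gf_-,f_-)\,dx=0$. So $f=0$.
\end{proof}

\begin{remark}\label{open}
We conjecture that every braided tensor category of exponential growth whose
monodromy group has a logarithm is of the form $\cC(G,u,t)$. Theorems \ref{main}
and \ref{unitary} fall short of this. They do not cover all semisimple categories
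with degenerate $S$-matrix, nor all categories with unipotent $\beta^2$.
Modularity enters through Theorem \ref{limit}, where it provides enough characters
$\chi_U$ and prevents cancellation between the terms of \eqref{exch}. For fusion
categories it is equivalent to triviality of the M\"uger center \cite{EGNO}. We
do not know whether this remains true when there are infinitely many simple
objects.
\end{remark}

\end{document}
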